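\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Ar}{\mathrm{Ar}}
\newcommand{\GS}{\mathrm{GS}}

\begin{document}
\title{Arakelov Invariants of General Curves of Large Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a general curve of large genus over a number field, Faltings' $\delta$-invariant and Zhang's invariants $\varepsilon$ and $\varphi$, summed over all places, are negligible compared with the Faltings height $h$. Outside a proper closed subset of the moduli space and up to an additive constant, the self-intersection of the admissible dualizing sheaf and the height of the Gross--Schoen cycle are therefore both $(12+o(1))h$ as the genus grows. The main step is the construction of a modular form whose exponents at every boundary point turn the dual graph into an expander.
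\end{abstract}
\maketitle

\section{Introduction}
The arithmetic Noether formula splits the Faltings height of a curve into the self-intersection of the dualizing sheaf and a sum of local terms, among them Faltings' $\delta$-invariant \cite{Fal84}. Further local terms separate this self-intersection from the height of the Gross--Schoen cycle \cite{Zha93,Zha10}. We determine how the height is distributed among these terms for a general curve of large genus: the local terms receive almost nothing.

\subsection{Results}
Let $X$ be a smooth projective curve of genus $g\ge2$ over $\Qb$. We write $h(X)$ for its stable Faltings height, $\omega_{\Ar}^2(X)$ and $\omega_a^2(X)$ for the self-intersections of its Arakelov and admissible dualizing sheaves, and $h_{\GS}(X)$ for the Beilinson--Bloch height of its canonical Gross--Schoen cycle. The sums of the local invariants $\delta$, $\varepsilon$ and $\varphi$ over all places are denoted by $h_\delta(X)$, $h_\varepsilon(X)$ and $h_\varphi(X)$. All these numbers are divided by the degree of a field of definition, see Section~\ref{seccurves}.

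A \emph{modular form} of weight $k$ is a section of the $k$-th power of the Hodge line bundle $\lambda$ on the stack $\Mb_g$ of stable curves over $\Q$. Let $\Delta_0$ be the divisor of curves with a non-separating node, and let $s_g$ be the infimum of $k/\ord_{\Delta_0}F$ over all non-zero modular forms $F$ of weight $k\ge1$. This is at most the usual slope of $\Mb_g$. Bakker and Grushevsky \cite{BG26} recently proved that the latter tends to zero, so that
\begin{equation}\label{BG}
\lim_{g\to\infty}s_g=0.
\end{equation}
We set
$$\eta_g=s_g+\frac{C}{(\log g)^2},$$
where $C$ is a sufficiently large absolute constant. Thus $\eta_g\to0$.

\begin{Thm}\label{main}
For every sufficiently large $g$ there are a proper Zariski closed subset $Z\subset\M_g$ and a real number $b$ such that every curve $X\in\M_g(\Qb)$ outside $Z$ satisfies
$$h_\delta(X)+h_\varepsilon(X)\le\tfrac43\eta_g\,h(X)+b\qquad\text{and}\qquad h_\varphi(X)\le\tfrac16\eta_g\,h(X)+b.$$
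\end{Thm}

It follows that the global Arakelov invariants of a general curve are asymptotically proportional.

\begin{Cor}\label{corheights}
After enlarging $b$, every curve $X\in\M_g(\Qb)$ outside $Z$ satisfies
\begin{gather*}
\left(12-\tfrac43\eta_g\right)h(X)-b\le\omega_a^2(X)\le\omega_{\Ar}^2(X)\le12h(X)+b,\\
\left(12-\tfrac32\eta_g\right)h(X)-b\le h_{\GS}(X)\le\left(12+\tfrac{18}{g-1}\right)h(X)+b.
\end{gather*}
\end{Cor}

The upper bounds are known and hold for all curves. Yuan \cite[Theorem 1.4]{Yua21} proved that $\omega_a^2$ and $\max(h,1)$ are comparable on all of $\M_g$. Gao and Zhang \cite{GZ24} proved for $g\ge3$ that $h_{\GS}\ge c\,h-b$ on a dense open subset of $\M_g$, with some $c=c(g)>0$. By the corollary, the best coefficient that can be achieved on a dense open subset tends to $12$ in both problems. The set $Z$ cannot be omitted, since $h_{\GS}$ vanishes on hyperelliptic curves.

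Zhang \cite[Conjecture 1.4.1]{Zha10} conjectured that $\omega_a^2\ge\frac{2g-2}{2g+1}h_\varphi$ for all curves, and Wilms \cite{Wil22} proved this with half the coefficient. Our results show that, outside $Z$ and up to an additive constant, the inequality holds with a coefficient that tends to infinity with $g$. They do not settle the conjecture, because we control neither $Z$ nor $b$.

Theorem~\ref{main} is the sum of local inequalities. We put $\Qb_\infty=\C$.

\begin{Thm}\label{local}
For every sufficiently large $g$ there are a non-zero modular form $F$ of some weight $k\ge1$ and real numbers $b_p$ for $p\le\infty$, almost all of them zero, such that every smooth projective curve $X$ of genus $g$ over $\Qb_p$ satisfies
$$\delta(X)+\varepsilon(X)\le-\tfrac{4\eta_g}{3k}\log\|F\|(X)+b_p,\qquad\varphi(X)\le-\tfrac{\eta_g}{6k}\log\|F\|(X)+b_p.$$
\end{Thm}

Here $\varepsilon(X)=0$ if $p=\infty$. For hyperelliptic Riemann surfaces, Wilms \cite[Section 4.3]{Wil17} bounded $\delta$ in this way by the discriminant form, with the coefficient $12$ in place of $\frac43\eta_g$. He also showed that the underlying formulas fail for general Riemann surfaces. His general formulas allow us to pass from $\delta$ to two other analytic invariants: the mean value $H(X)$ of $\log\|\theta\|$ on the Jacobian and the Arakelov--Green function $G$.

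\begin{Cor}\label{corgreen}
With $F$ as in Theorem~\ref{local}, there is a real number $b$ such that every compact Riemann surface $X$ of genus $g$ satisfies
\begin{align*}
-H(X)&\le-\tfrac{\eta_g}{18k}\log\|F\|(X)+b,\\
\sup_{P,Q\in X}\log G(P,Q)&\le-\tfrac{(g+1)\eta_g}{18gk}\log\|F\|(X)+b.
\end{align*}
\end{Cor}

The last application concerns the arithmetic Bogomolov--Miyaoka--Yau inequality. Parshin \cite{Par88} proposed a bound of the shape $\omega_{\Ar}^2\le a\,h_\delta+c$ for semistable curves over a number field $K$, where $a$ is absolute and $c$ depends only on $g$ and $K$.

\begin{Cor}\label{corparshin}
Let $g$ be sufficiently large and let $0\le a<9/\eta_g-1$. For any real numbers $c$ and $d$, the curves which are defined over a number field of degree at most $d$ and satisfy $\omega_{\Ar}^2(X)\le a\,h_\delta(X)+c$ are not Zariski dense in $\M_g$.
\end{Cor}

Hence Parshin's inequality, with any absolute constant $a$, implies for large $g$ that the semistable curves over a fixed number field are not Zariski dense in $\M_g$, as the Bombieri--Lang conjecture predicts.

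The proofs of these five statements do not use \eqref{BG}. We need it only to know that $\eta_g\to0$. The classical bound $s_g\le6+14/g$ of \cite{EH87} already gives the lower coefficients $4-o(1)$ and $3-o(1)$ in Corollary~\ref{corheights}.

\subsection{Main ideas of the proof}
A form of small slope controls the number of nodes in the reductions of a curve. But $\varepsilon$ and $\varphi$ can exceed this number by a factor of order $g$. This happens even without separating nodes, for example if two curves of the same genus meet in two points. The growth of Faltings' $\delta$-invariant has the same feature. Since the slope is at least of order $1/g$ by \cite{Pan12}, a bound for it cannot make up for this factor. We have to work with boundary strata of every codimension.

\subsubsection*{Expanding exponents}
Near a stable curve, a form of weight $k$ is a power series in the smoothing parameters $t_e$ of the nodes. Given a monomial $\prod t_e^{j_e}$, we regard $\sqrt{j_e/k}$ as a capacity on the edge $e$ of the dual graph. We construct a form such that, at every stable curve and for every monomial that occurs, every cut of the dual graph has large capacity. This is a system of linear conditions, and we bound their number by Weil--Petersson volumes. The use of these volumes to count vanishing conditions appears in \cite{BG26}. The integrals that arise for us are those by which Mirzakhani \cite{Mir13} bounded the Cheeger constant of a random hyperbolic surface.

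\subsubsection*{From expansion to resistances}
The excess of $\varepsilon$ and $\varphi$ over the number of nodes is measured by a weighted sum $\rho$ of effective resistances in the reduction graph. We bound $\rho$ by a linear function of the edge lengths whose coefficients are, up to a constant, the exponents $1+j_e/k$ divided by $(\log g)^2$. For this we spread each vertex by the heat flow and then transport the spread mass by a Leighton--Rao flow.

This proves Theorem~\ref{local} for one-parameter degenerations in characteristic zero. Yuan's adelic divisors on the moduli space carry the inequality over to all places.

\subsection{Overview}
Section~\ref{secinv} introduces the invariants and reduces the problem to $\rho$. In Section~\ref{secres} we estimate $\rho$ for graphs with expanding capacities. The modular form is constructed in Section~\ref{secforms}. Section~\ref{secarith} contains the proofs of the statements above.

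\section{Invariants}\label{secinv}
This section fixes our normalizations and collects the known relations that we use.

\subsection{Invariants of graphs}\label{secgraphs}
Let $\Gamma$ be the dual graph of a stable curve of genus $g$, with vertex set $V$, edge set $E$ and edge lengths $\ell_e>0$. We put $N=2g-2$ throughout. If $q(v)$ is the geometric genus of the component $v$, its \emph{mass} is
$$m(v)=2q(v)-2+\val(v).$$
For $W\subseteq V$ we write $m(W)=\sum_{v\in W}m(v)$, and $\partial W$ for the set of edges with exactly one end in $W$. We have $m(V)=N$, and stability gives
\begin{equation}\label{stable}
m(v)\ge1\qquad\text{and}\qquad\val(v)\le3m(v).
\end{equation}
We orient each edge $e$ arbitrarily, from $e^-$ to $e^+$.

Let $\delta(\Gamma)$ be the total length of $\Gamma$ and $\delta_0(\Gamma)$ the total length of the non-separating edges. Let $r$ be the effective resistance on $\Gamma$. It is a metric bounded by the path metric, and for vertices $v,w$ it is the least number such that
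\begin{equation}\label{dirichlet}
(u(v)-u(w))^2\le r(v,w)\sum_e\frac{du(e)^2}{\ell_e}
\end{equation}
for all $u\colon V\to\R$, where $du(e)=u(e^-)-u(e^+)$. We set
$$\rho(\Gamma)=\frac1N\sum_{v,w\in V}m(v)m(w)\,r(v,w).$$
The number $\tau(\Gamma)=\frac14\int_\Gamma\left(\frac{d}{dx}r(x,v)\right)^2dx$ does not depend on the vertex $v$, see \cite{BR07}. By Cinkir \cite[Section 4]{Cin11}, Zhang's invariants are
\begin{equation}\label{cinkir}
\varepsilon=\frac{4g-4}{g}\tau+\frac{N}{2g}\rho,\qquad\varphi=\frac{5g-2}{g}\tau+\frac{N}{4g}\rho-\frac{\delta}{4}.
\end{equation}
Both are non-negative, see \cite[Theorem 2.11]{Cin11} for $\varphi$.

\begin{Lem}\label{lemrho}
For every $\Gamma$ we have
$$\delta\le\delta_0+\rho,\qquad\delta+\varepsilon\le\tfrac43(\delta_0+27\rho),\qquad\varphi\le\tfrac16(\delta_0+27\rho).$$
\end{Lem}
\begin{proof}
The resistance $r(v,w)$ is at least the total length of the edges that separate $v$ from $w$. The ordered pairs separated by a given separating edge have total weight $\sum m(v)m(w)\ge2(N-1)\ge N$. This gives the first inequality.

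On an edge $e$, the derivative of $r(x,v)$ is an affine function with values in $[-1,1]$, so its variance is at most $\frac13$. By the triangle inequality, its mean has absolute value at most $r(e^-,e^+)/\ell_e\le1$. Hence the integral of its square over $e$ is at most $\ell_e/3+r(e^-,e^+)$. The triangle inequality and \eqref{stable} also give
$$\sum_er(e^-,e^+)\le\sum_{w}\frac{m(w)}{N}\sum_v\val(v)\,r(v,w)\le3\rho.$$
Thus $\tau\le\frac1{12}\delta+\frac34\rho$. By \eqref{cinkir} we get $\varepsilon\le\frac13\delta+4\rho$ and $\varphi\le\frac16\delta+\frac{17}4\rho$. It remains to insert $\delta\le\delta_0+\rho$.
\end{proof}

\subsection{Invariants of curves}\label{seccurves}
Consider a smooth curve with stable reduction over a discretely valued field. Its reduction graph is the dual graph of the geometric special fibre, where a node with local equation $xy=t_e$ has length $-\log|t_e|$. This defines $\delta(X)$, $\varepsilon(X)$ and $\varphi(X)$, in particular for curves $X$ over $\Qb_p$, where $|p|=1/p$. The stable model also defines a norm on the fibre of $\lambda$, and so the number $\|F\|(X)$ for a modular form $F$.

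For $X$ over $\C$, we let $\delta(X)$ be Faltings' invariant and $\varphi(X)$ the Zhang--Kawazumi invariant, both normalized as in \cite{Wil17}, and we put $\varepsilon(X)=0$. The norm on $\lambda$ comes from the inner product $\frac i2\int_X\alpha\wedge\overline\beta$. We have $\varphi(X)\ge0$, and Wilms \cite[Section 1.1]{Wil17} proved for $g\ge5$ that
\begin{gather}
\delta(X)=-24H(X)+2\varphi(X)-8g\log2\pi>-2g\log2\pi^4,\label{wilms1}\\
\sup_{P,Q\in X}\log G(P,Q)<\tfrac{g+1}{24g}\delta(X)+\tfrac34g\log g+4.\label{wilms2}
\end{gather}

For $X$ over a number field $K$ we define
$$h_\delta(X)=\frac1{[K:\Q]}\sum_{p\le\infty}\ \sum_{\sigma\colon K\to\Qb_p}\delta(X_\sigma),$$
and likewise $h_\varepsilon(X)$ and $h_\varphi(X)$. If $F$ has weight $k$ and $F(X)\ne0$, then
\begin{equation}\label{heightF}
k\,h(X)=-\frac1{[K:\Q]}\sum_{p\le\infty}\ \sum_{\sigma\colon K\to\Qb_p}\log\|F\|(X_\sigma).
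\end{equation}
The Noether formula \cite{Fal84,MB89} and the formulas of Zhang \cite[Section 5]{Zha93}, \cite[Theorem 1.3.1]{Zha10} read
\begin{equation}\label{global}
\begin{gathered}
\omega_{\Ar}^2=12h-h_\delta+4g\log2\pi,\\
\omega_a^2=\omega_{\Ar}^2-h_\varepsilon\ge0,\qquad h_{\GS}=\frac{2g+1}{2g-2}\,\omega_a^2-h_\varphi.
\end{gathered}
\end{equation}

\section{Resistances}\label{secres}
Let $\Gamma$ be as in Section~\ref{secgraphs}. For integers $0\le m\le N$ we put
$$L(m)=\frac14\log\binom Nm.$$
We call a family of real numbers $c_e\ge0$, $e\in E$, \emph{expanding} if
\begin{equation}\label{expanding}
\sum_{e\in\partial W}c_e\ge L(m(W))
\end{equation}
for all $W\subseteq V$. The aim of this section is the following estimate. From now on, $g$ is sufficiently large and the constants implied by $\ll$ are absolute.

\begin{Pro}\label{prores}
If $(c_e)$ is expanding, then
$$\rho(\Gamma)\ll\frac1{(\log g)^2}\sum_e\ell_e(1+c_e^2).$$
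\end{Pro}

\subsection{Cuts and routings}
We first note that only connected pieces matter.

\begin{Lem}\label{lembonds}
If \eqref{expanding} holds whenever both $W$ and $V\setminus W$ span non-empty connected subgraphs, then $(c_e)$ is expanding.
\end{Lem}
\begin{proof}
We have $L(N-m)=L(m)$ and $L(m+m')\le L(m)+L(m')$. Suppose first that $W$ is connected, and let $W_i'$ be the components of $V\setminus W$. Each $W_i'$ has connected complement, and $\partial W$ is the disjoint union of the $\partial W_i'$. So the left side of \eqref{expanding} is at least $\sum_iL(m(W_i'))\ge L(N-m(W))=L(m(W))$. For arbitrary $W$, add the inequalities for its components.
\end{proof}

For the rest of the section we fix an expanding family. We may assume that $\Gamma$ has at least two vertices, since otherwise $\rho=0$. Put $y_e=8c_e/\log N$. From $\binom Nm\ge(N/m)^m$ we obtain
\begin{align}
\sum_{e\in\partial W}y_e&\ge m(W)&&\text{if }m(W)\le\sqrt N,\label{smallsets}\\
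\sum_{e\in\partial W}y_e&\ge\frac{m(W)}{\log N}&&\text{if }m(W)\le N/2.\label{largesets}
\end{align}

For functions on $V$ we use the inner product $\langle u,u'\rangle=\sum_vm(v)u(v)u'(v)$ with its norm $\|u\|$, the norm $\|u\|_1=\sum_vm(v)|u(v)|$ and the mean $\bar u=\langle u,1\rangle/N$. A \emph{routing} is a family of functions $R_e\colon V\to\R$, $e\in E$, such that
$$u-\bar u=\sum_edu(e)\,R_e\qquad\text{for all }u\colon V\to\R.$$

\begin{Lem}\label{lemrouting}
Every routing satisfies $\rho(\Gamma)\le2\sum_e\ell_e\|R_e\|^2$.
\end{Lem}
\begin{proof}
We have $u(v)-u(w)=\sum_edu(e)(R_e(v)-R_e(w))$. By Cauchy--Schwarz and \eqref{dirichlet}, this gives $r(v,w)\le\sum_e\ell_e(R_e(v)-R_e(w))^2$. Now use
$$\sum_{v,w}m(v)m(w)(R_e(v)-R_e(w))^2=2N\|R_e\|^2-2\langle R_e,1\rangle^2.\qedhere$$
\end{proof}

\begin{Lem}\label{lemLR}
There is a routing with $\|R_e\|^2\le\|R_e\|_1\ll y_e(\log N)^2$ for all $e$.
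\end{Lem}
\begin{proof}
We use the theorem of Leighton and Rao \cite{LR99} on product multicommodity flows. Consider a graph with $n\ge2$ vertices, capacities on the edges, and demands between pairs of vertices which are products of vertex weights. If every cut has capacity at least $\alpha$ times the demand it separates, then all demands can be routed simultaneously with a load of $O(\alpha^{-1}\log n)$ times the capacity on each edge.

Take the capacities $y_e$ and the demand $m(v)m(w)/N$ for each ordered pair $(v,w)$. A set $W$ with $m(W)\le N/2$ separates a demand of at most $2m(W)$. By \eqref{largesets} we can take $\alpha=1/(2\log N)$, and $n\le N$ by \eqref{stable}. We obtain unit flows $f_{vw}$ from $v$ to $w$, each a convex combination of simple paths, with
$$\sum_{v,w}\frac{m(v)m(w)}N|f_{vw}(e)|\ll y_e(\log N)^2.$$
Since $u(v)-u(w)=\sum_ef_{vw}(e)\,du(e)$, the functions $R_e(v)=\frac1N\sum_wm(w)f_{vw}(e)$ form a routing. They satisfy $|R_e|\le1$ and the required bound for $\|R_e\|_1$.
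\end{proof}

\subsection{The heat flow}
We improve this routing by using the stronger expansion of small sets. Let $U$ be a parameter with $(\log N)^8\le U\le\sqrt N$, and put
$$a_e=\min(y_e,U)^2,\qquad\mathcal E(u)=\sum_ea_e\,du(e)^2.$$
Let $D_e$ be the function on $V$ with $\langle D_e,u\rangle=du(e)$ for all $u$. It satisfies $\|D_e\|_1\le2$. The Laplacian $Au=\sum_ea_e\,du(e)D_e$ is self-adjoint with $\langle Au,u\rangle=\mathcal E(u)$. The operators $P_t=e^{-tA}$ are self-adjoint, preserve positivity and fix the constants. Hence they do not increase $\|\cdot\|_1$. The next lemma follows the classical arguments of Cheeger and Nash.

\begin{Lem}\label{lemheat}
For all $u\colon V\to\R$ and $t\ge0$ we have
$$\|P_tu\|^2\le e^{-t/3}\|u\|^2+\frac2U\|u\|_1^2.$$
\end{Lem}
\begin{proof}
By \eqref{smallsets} we have $\sum_{e\in\partial W}\sqrt{a_e}\ge m(W)$ whenever $m(W)\le U$. Let $f\ge0$ be supported on a set of mass at most $U$. Integrating this inequality over the level sets of $f^2$ and using \eqref{stable}, we get
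$$\|f\|^2\le\sum_e\sqrt{a_e}\,|df(e)|\,(f(e^-)+f(e^+))\le\sqrt{6\mathcal E(f)}\,\|f\|.$$
So $\|f\|^2\le6\mathcal E(f)$. For arbitrary $u$ we apply this to $f=\max(|u|-s,0)$ with $s=\|u\|_1/U$, whose support has mass at most $U$. Since $u^2\le f^2+2s|u|$ and $\mathcal E(f)\le\mathcal E(u)$, we obtain
$$\|u\|^2\le6\mathcal E(u)+\frac2U\|u\|_1^2.$$
Applied to $P_tu$, this gives
$$\frac d{dt}\|P_tu\|^2=-2\mathcal E(P_tu)\le-\frac13\left(\|P_tu\|^2-\frac2U\|u\|_1^2\right),$$
and the lemma follows by integration.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prores}]
Let $(R_e)$ be the routing of Lemma~\ref{lemLR}. We set
$$T=\lceil12\log\log N\rceil,\qquad S_e^t=a_e\int_0^tP_sD_e\,ds.$$
Then $\sum_edu(e)S_e^T=u-P_Tu$ and $\sum_edu(e)P_TR_e=P_Tu-\bar u$. Hence the functions $S_e^T+P_TR_e$ form a routing, and Lemma~\ref{lemrouting} gives
\begin{equation}\label{twoterms}
\rho(\Gamma)\le4\sum_e\ell_e\left(\|S_e^T\|^2+\|P_TR_e\|^2\right).
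\end{equation}
By Lemmas~\ref{lemLR} and \ref{lemheat},
\begin{equation}\label{secondterm}
\|P_TR_e\|^2\ll\frac{y_e}{(\log N)^2}+\frac{y_e^2(\log N)^4}U\ll y_e^2+\frac1{(\log N)^4}.
\end{equation}

We estimate $S_e^T$ in two ways. For any $u$, put $u'=\int_0^tP_su\,ds$. Since $(1-e^{-tx})^2/x\le t$ for $x>0$, the spectral theorem gives $\mathcal E(u')\le t\|u\|^2$. Therefore $\langle S_e^t,u\rangle^2=a_e^2\,du'(e)^2\le ta_e\|u\|^2$, which means
\begin{equation}\label{firstbound}
\|S_e^t\|^2\le ta_e.
\end{equation}
Further, $S_e^T=\sum_{n=0}^{T-1}P_nS_e^1$, where $\|S_e^1\|^2\le a_e$ and $\|S_e^1\|_1\le2a_e$. So Lemma~\ref{lemheat} gives
\begin{equation}\label{secondbound}
\|S_e^T\|\le7\sqrt{a_e}+\frac{3Ta_e}{\sqrt U}.
\end{equation}
Note that $T\le U^{1/4}$. If $y_e\le U^{1/4}$, then $\|S_e^T\|\le10y_e$ by \eqref{secondbound}. If $y_e\ge U^2$, then $\|S_e^T\|^2\le TU^2\le y_e^2$ by \eqref{firstbound}. In the remaining range $U^{1/4}<y_e<U^2$ we still have $\|S_e^T\|^2\le Ty_e^2$ by \eqref{firstbound}.

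We remove the factor $T$ by varying $U$. Let $U_i=(\log N)^{8^i}$ for $1\le i\le M$, where $M$ is the largest integer with $U_M\le\sqrt N$. Then $M\ge\frac13\log\log N$, so $T\ll M$. The open intervals $(U_i^{1/4},U_i^2)$ are disjoint, so each $y_e$ lies in at most one of them. Averaging \eqref{twoterms} over $U=U_1,\dots,U_M$ and using \eqref{secondterm}, we find
$$\rho(\Gamma)\ll\sum_e\ell_e\left(y_e^2+\frac1{(\log N)^4}\right).$$
Since $y_e=8c_e/\log N$, the proposition follows.
\end{proof}

\section{Modular forms}\label{secforms}
We now construct a modular form that dominates $\rho$. All stacks in this section are over $\Q$. We refer to \cite{ACG11} for the standard facts on their boundary strata and tautological line bundles.

\subsection{Weil--Petersson volumes}
On $\Mb_{\gamma,n}$, the cotangent line classes $\psi_i$ are nef and the Arbarello--Cornalba class $\kappa=\kappa_1$ is ample. On $\Mb_g$ we have $\kappa=12\lambda-\Delta$, where $\Delta$ is the total boundary. We use the same letters for these classes and for the corresponding line bundles. By \cite{Mir07}, the Weil--Petersson volumes are
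$$V_{\gamma,n}(x_1,\dots,x_n)=\int_{\Mb_{\gamma,n}}\exp\Big(2\pi^2\kappa+\frac12\sum_ix_i^2\psi_i\Big),$$
where we integrate over the stack. We write $V_{\gamma,n}=V_{\gamma,n}(0,\dots,0)$ and $V_g=V_{g,0}$. Mirzakhani \cite[Lemma 3.2]{Mir13} proved
\begin{gather}
V_{\gamma,n}(x_1,\dots,x_n)\le e^{(x_1+\dots+x_n)/2}\,V_{\gamma,n}\quad\text{for }x_i\ge0,\label{mir1}\\
V_{\gamma,n}\le V_{\gamma+1,n-2}\quad\text{for }n\ge4.\label{mir2}
\end{gather}
By Mirzakhani and Zograf \cite{MZ15}, there is a constant $C_1>0$ such that for fixed $n\ge0$ and $\gamma\to\infty$
\begin{equation}\label{mz}
V_{\gamma,n}\sim C_1\frac{(2\gamma-3+n)!\,(4\pi^2)^{2\gamma-3+n}}{\sqrt\gamma}.
\end{equation}

A \emph{cut type} is a pair $\beta=(m,n)$ of positive integers with $m\le N/2$ for which there are integers $g_1,g_2\ge0$ with $2g_1-2+n=m$ and $2g_2-2+n=N-m$. For such a pair we set
$$I_\beta=\int_{\substack{x_1,\dots,x_n\ge0\\x_1+\dots+x_n\le L(m)}}V_{g_1,n}(x)\,V_{g_2,n}(x)\,x_1\cdots x_n\,dx_1\cdots dx_n.$$

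\begin{Lem}\label{lemvolume}
We have $\sum_\beta I_\beta\ll V_g/\sqrt N$, where the sum runs over all cut types.
\end{Lem}
\begin{proof}
By \eqref{mir2}, and by \eqref{mz} for $n\le3$, we have
$$V_{\gamma,n}\ll\frac{(\chi-1)!\,(4\pi^2)^{\chi-1}}{\sqrt\chi},\qquad\chi=2\gamma-2+n,$$
uniformly in $\gamma$ and $n$. For $V_g$ the reverse inequality holds as well. Hence
$$\frac{V_{g_1,n}V_{g_2,n}}{V_g}\ll\left(\frac N{m(N-m)}\right)^{3/2}\binom Nm^{-1}\ll m^{-3/2}\binom Nm^{-1}.$$
By \eqref{mir1} we have $I_\beta\le V_{g_1,n}V_{g_2,n}\,e^{L(m)}L(m)^{2n}/(2n)!$. We sum over $n$ and use $e^{2L(m)}=\binom Nm^{1/2}$ to get
$$\sum_\beta I_\beta\ll V_g\sum_{1\le m\le N/2}m^{-3/2}\binom Nm^{-1/2}\ll\frac{V_g}{\sqrt N}.\qedhere$$
\end{proof}

\subsection{Vanishing along boundary strata}
For a cut type $\beta$, let
$$\xi_\beta\colon\Mb_\beta=\Mb_{g_1,n}\times\Mb_{g_2,n}\to\Mb_g$$
be the morphism that glues the marked points in pairs. \'Etale locally it is a closed immersion with ideal $(t_1,\dots,t_n)$, where $t_i$ is the smoothing parameter of the $i$-th node and is well defined up to a unit. The conormal bundle is the direct sum of the line bundles $\mathcal N_i$ generated by the $t_i$. The class of $\mathcal N_i$ is the sum of the classes $\psi_i$ of the two factors, and $\xi_\beta^*\kappa$ is the sum of their classes $\kappa$. For $j\in\Z_{\ge0}^n$ we write $t^j=\prod t_i^{j_i}$ and $\mathcal N^j=\bigotimes\mathcal N_i^{j_i}$.

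For a positive integer $l$ we put
$$J_\beta(l)=\Big\{j\in\Z_{\ge0}^n\ \Big|\ \sum_i2\pi\sqrt{j_i/l}\le L(m)\Big\}.$$
Let $H_\beta(l)\subseteq H^0(\Mb_g,\kappa^l)$ be the space of sections which, at every geometric point of $\Mb_\beta$, lie in the ideal generated by the $t^j$ with $j\notin J_\beta(l)$. We write $D=3g-3$.

\begin{Lem}\label{lemcodim}
For fixed $g$ and for sufficiently divisible $l\to\infty$, the codimension of $H_\beta(l)$ is at most $(2I_\beta+o(1))\,(l/2\pi^2)^D$.
\end{Lem}
\begin{proof}
List the elements of $J_\beta(l)$ in order of non-decreasing total degree. Every initial segment $J'$ of this list is closed under decreasing a coordinate. Let $\mathcal I_{J'}$ be the ideal generated by the $t^i$ with $i\notin J'$, and let $j$ be the next element of the list. Then $\mathcal I_{J'}/\mathcal I_{J'\cup\{j\}}$ is the line bundle $\mathcal N^j$ on $\Mb_\beta$. So a section of $\kappa^l$ that lies in $\mathcal I_{J'}$ has a leading coefficient in $H^0(\Mb_\beta,\xi_\beta^*\kappa^l\otimes\mathcal N^j)$, and this coefficient vanishes exactly if the section lies in $\mathcal I_{J'\cup\{j\}}$. Hence
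\begin{equation}\label{filtration}
\operatorname{codim}H_\beta(l)\le\sum_{j\in J_\beta(l)}h^0\left(\Mb_\beta,\xi_\beta^*\kappa^l\otimes\mathcal N^j\right).
\end{equation}

Choose $\nu\ge1$ such that the $\nu$-th powers of $\xi_\beta^*\kappa$ and of the $\mathcal N_i$ descend to the coarse space of $\Mb_\beta$, and let $\nu$ divide $l$. Write $j=\nu j'+j''$ with $0\le j_i''<\nu$. The direct image of $\xi_\beta^*\kappa^l\otimes\mathcal N^j$ on the coarse space is the tensor product of three sheaves: the $(l/\nu)$-th power of an ample line bundle, a nef line bundle, and the direct image of $\mathcal N^{j''}$. The last is one of finitely many coherent sheaves of rank at most one. By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz04}, the higher cohomology vanishes for large $l$, uniformly in $j$. For each $j''$ the Euler characteristic is a polynomial in $(l,j')$, whose part of degree $D-n$ is the rank times the top self-intersection divided by $(D-n)!$.

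The generic automorphism group of $\Mb_\beta$ has order at most $2$, and $j=O(l)$ on $J_\beta(l)$. With $x_i=2\pi\sqrt{j_i/l}$, the summand in \eqref{filtration} is therefore at most
\begin{multline*}
2\int_{\Mb_\beta}\exp\Big(l\,\xi_\beta^*\kappa+\sum_ij_i\,c_1(\mathcal N_i)\Big)+O(l^{D-n-1})\\
=2\left(\frac l{2\pi^2}\right)^{D-n}V_{g_1,n}(x)\,V_{g_2,n}(x)+O(l^{D-n-1}),
\end{multline*}
where the implied constant depends only on $g$. The sum over $j$ is a Riemann sum with $O(l^n)$ terms, and $dj_i=\frac l{2\pi^2}x_i\,dx_i$. This gives the stated bound.
\end{proof}

\subsection{A form dominating the resistances}
By an \emph{arc} we mean a stable curve of genus $g$ with smooth generic fibre over $\Omega[[z]]$, where $\Omega$ is an algebraically closed field of characteristic zero and $-\log|z|=1$. An arc has a reduction graph $\Gamma$, and a modular form $F$ has an order of vanishing $\ord F\in\Z_{\ge0}\cup\{\infty\}$ on it.

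\begin{Thm}\label{thmrho}
There is an absolute constant $C_0>0$ with the following property. For every sufficiently large $g$ there is a non-zero modular form $F_1$ of some weight $k_1\ge1$ such that on every arc
$$\rho(\Gamma)\le\frac{C_0}{(\log g)^2}\cdot\frac{\ord F_1}{k_1}.$$
\end{Thm}
\begin{proof}
Since $\kappa$ is ample, $H^0(\Mb_g,\kappa^l)$ has dimension $(V_g+o(1))(l/2\pi^2)^D$ for sufficiently divisible $l\to\infty$. By Lemma~\ref{lemvolume} we have $2\sum_\beta I_\beta<V_g$ for large $g$. So by Lemma~\ref{lemcodim} there are an integer $l$ and a non-zero section $f$ which lies in $H_\beta(l)$ for all cut types $\beta$. Let $F_1$ be its image under the inclusion $\kappa^l=\lambda^{12l}(-l\Delta)\subset\lambda^{12l}$, so that $k_1=12l$.

Consider an arc. The universal deformation ring of its special fibre is a power series ring over $\Omega$ in the smoothing parameters $t_e$, $e\in E$, and further variables. The arc gives a local homomorphism from this ring to $\Omega[[z]]$, under which $t_e$ has order $\ell_e$. Expand $f$ in a trivialization of $\kappa^l$. Among the monomials that occur, choose one whose exponents $j_e$ of the $t_e$ minimize $\sum_ej_e\ell_e$. Then
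$$\ord F_1\ge\sum_e(l+j_e)\ell_e.$$

Put $c_e=2\pi\sqrt{j_e/l}$. Suppose that $W$ and $V\setminus W$ are non-empty and connected, with $m(W)\le N/2$. Normalizing the special fibre at the nodes in $\partial W$ gives a point of $\Mb_\beta$ for $\beta=(m(W),\#\partial W)$. A power series lies in a monomial ideal only if all of its monomials do. Since $f\in H_\beta(l)$, it follows that $(j_e)_{e\in\partial W}\notin J_\beta(l)$, which implies \eqref{expanding} for $W$ and for its complement. By Lemma~\ref{lembonds} the family $(c_e)$ is expanding. Proposition~\ref{prores} now gives
$$\rho(\Gamma)\ll\frac1{(\log g)^2}\sum_e\ell_e\left(1+\frac{4\pi^2j_e}l\right)\le\frac{48\pi^2}{(\log g)^2}\cdot\frac{\ord F_1}{k_1}.\qedhere$$
\end{proof}

\section{The arithmetic case}\label{secarith}
It remains to pass from arcs to the places of a number field and to draw the consequences.

\subsection{Adelic divisors}
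Choose a normal integral projective flat scheme $\overline S$ over $\Z$ with a finite surjective morphism to the stack of stable curves of genus $g$. Let $S\subset\overline S$ be the locus of smooth curves. Let $B$ be the pullback of $\Delta$ to $\overline S$, equipped with a strictly positive Green function.

We use adelic $\Q$-divisors on $S$ in the sense of Yuan and Zhang \cite{YZ21}. Such a divisor $\mathcal A$ has an underlying $\Q$-divisor on $S$ and a Green function $g_{\mathcal A}$, which can be evaluated at points of $S$ over valued fields. By definition, $\mathcal A$ can be approximated as follows. For every rational $\alpha>0$ there are a normal projective model $S'$ of $S$ dominating $\overline S$, and an arithmetic $\Q$-divisor $\mathcal A'$ on $S'$ with the same underlying divisor on $S$, such that
\begin{equation}\label{approx}
|g_{\mathcal A}-g_{\mathcal A'}|\le\alpha\,g_B.
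\end{equation}
At discretely valued points we have $g_B=\delta$. We need three adelic divisors.
\begin{enumerate}
\item The Hodge bundle with the norms of Section~\ref{seccurves} is an adelic line bundle on $S$, see \cite[Section 2.6]{YZ21}. So a non-zero modular form $F$ has an adelic divisor $\widehat{\operatorname{div}}F$ with Green function $-\log\|F\|$.
\item Yuan \cite[Section 3]{Yua21} constructed an adelic divisor $\Phi$ with underlying divisor zero, whose Green function is $\varphi$ at all discretely valued and all archimedean points.
\item The Deligne pairing $\langle\omega_a,\omega_a\rangle$ of the admissible dualizing sheaf is an adelic line bundle on $S$, see \cite[Section 2]{Yua21}. Mumford's isomorphism trivializes $\lambda^{12}\otimes\langle\omega_a,\omega_a\rangle^{-1}$ on $S$. The negative logarithm of the norm of this trivialization is $\delta+\varepsilon$ at discretely valued points \cite[Section 3]{Yua21}, and $\delta-4g\log2\pi$ at archimedean points \cite{MB89}. Adding the constant $4g\log2\pi$ at infinity, we obtain an adelic divisor $\mathcal D$ with underlying divisor zero and Green function $\delta+\varepsilon$.
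\end{enumerate}

\begin{Lem}\label{lemtransfer}
Let $\mathcal A$ be an adelic $\Q$-divisor on $S$ whose underlying divisor is effective on $S_\Q$. Suppose that there is an $\alpha>0$ such that $g_{\mathcal A}\ge2\alpha\delta$ at all divisorial valuations of the function field of $S_\Q$ over $\Q$. Then there are real numbers $b_p$ for $p\le\infty$, almost all of them zero, such that $g_{\mathcal A}\ge-b_p$ on $S(\Qb_p)$.
\end{Lem}
\begin{proof}
We may assume that $\alpha$ is rational. Choose $S'$ and $\mathcal A'$ as in \eqref{approx}. Let $Y$ be a prime divisor of $S'_\Q$ outside $S_\Q$. The coefficient of $Y$ in $\mathcal A'-\alpha B$ is the value of $g_{\mathcal A'}-\alpha g_B$ at the valuation $\ord_Y$. This value is at least $g_{\mathcal A}-2\alpha\delta\ge0$. Hence $\mathcal A'-\alpha B$ is effective on the normal projective variety $S'_\Q$. Its Green function is therefore bounded below at every place of $\Q$, and non-negative at almost all places. Finally, $g_{\mathcal A}\ge g_{\mathcal A'}-\alpha g_B$ by \eqref{approx}.
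\end{proof}

\subsection{Main result}
We take $C=28C_0+1$ in the definition of $\eta_g$, with $C_0$ as in Theorem~\ref{thmrho}.

\begin{proof}[Proof of Theorem~\ref{local}]
Choose rational numbers $s$, $t$ and $\eta$ with
$$s_g<s<s_g+\frac1{(\log g)^2},\qquad\frac{27C_0}{(\log g)^2}<t<\frac{28C_0}{(\log g)^2},\qquad s+t<\eta<\eta_g.$$
By the definition of $s_g$, there is a non-zero modular form $F_0$ of some weight $k_0\ge1$ that vanishes along $\Delta_0$ to order at least $k_0/s$. On every arc it satisfies $\delta_0(\Gamma)\le s\ord(F_0)/k_0$. Let $F_1$ be the form of Theorem~\ref{thmrho}. Choose positive integers $n_0,n_1$ with $n_0k_0/s=n_1k_1/t$, and put
$$F=F_0^{n_0}F_1^{n_1},\qquad k=n_0k_0+n_1k_1.$$
On every arc we then have
$$\delta_0(\Gamma)+27\rho(\Gamma)\le s\frac{\ord F_0}{k_0}+t\frac{\ord F_1}{k_1}=(s+t)\frac{\ord F}k.$$
By Lemma~\ref{lemrho} it follows that
\begin{equation}\label{arcs}
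\max\left(\delta(\Gamma),\ \tfrac34(\delta(\Gamma)+\varepsilon(\Gamma)),\ 6\varphi(\Gamma)\right)\le(s+t)\frac{\ord F}k.
\end{equation}

A divisorial valuation of the function field of $S_\Q$ gives an arc after completion and extension of the residue field. Since $\eta>s+t$, inequality \eqref{arcs} shows that each of the three adelic divisors
$$\tfrac{4\eta}{3k}\widehat{\operatorname{div}}F-\mathcal D,\qquad\tfrac{\eta}{6k}\widehat{\operatorname{div}}F-\Phi,\qquad\widehat{\operatorname{div}}F$$
satisfies the hypothesis of Lemma~\ref{lemtransfer}. Every smooth curve of genus $g$ over $\Qb_p$ comes from a point of $S(\Qb_p)$. So the first two divisors give the asserted inequalities with $\eta$ in place of $\eta_g$. The third gives a lower bound for $-\log\|F\|$ at each place, equal to zero at almost all of them. This allows us to replace $\eta$ by the larger number $\eta_g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
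Let $Z$ be the zero locus in $\M_g$ of the form $F$ of Theorem~\ref{local}, and let $b=\sum_pb_p$. For $X$ outside $Z$, sum the local inequalities over all $p$ and all embeddings into $\Qb_p$ of a field of definition, and apply \eqref{heightF}.
\end{proof}

\begin{Rem}
The factor $\frac43$ in front of $s_g$ is asymptotically best possible. Along a general disc transversal to $\Delta_0$ one has $\delta(X_t)\sim-\frac{4g-1}{3g}\log|t|$ by \cite{Wen91}. Hence a bound $\delta\le-\frac ak\log\|F\|+b$ on $\M_g(\C)$, for a non-zero form $F$ of weight $k$, forces $a\ge\frac{4g-1}{3g}s_g$.
\end{Rem}

\begin{Rem}
Summing \eqref{arcs} over the points of a smooth projective curve proves Theorem~\ref{main} over one-variable function fields of characteristic zero, with the same $Z$ and with $b=0$.
\end{Rem}

\subsection{Applications}
In the following proofs, $O(1)$ denotes a constant that does not depend on $X$.

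\begin{proof}[Proof of Corollary~\ref{corheights}]
We have $h_\varepsilon\ge0$ and $h_\varphi\ge0$, and $h_\delta>-2g\log2\pi^4$ by \eqref{wilms1}. So \eqref{global} gives, for all curves,
$$\omega_a^2\le\omega_{\Ar}^2\le12h+6g\log2\pi^2,\qquad h_{\GS}\le\tfrac{2g+1}{2g-2}\left(12h+6g\log2\pi^2\right).$$
These are the upper bounds. Outside $Z$, Theorem~\ref{main} and \eqref{global} give
$$\omega_a^2\ge12h-h_\delta-h_\varepsilon\ge\left(12-\tfrac43\eta_g\right)h+O(1).$$
Since $\omega_a^2\ge0$, we also get $h_{\GS}\ge\omega_a^2-h_\varphi\ge\left(12-\frac32\eta_g\right)h+O(1)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corgreen}]
By \eqref{wilms1} and $\varphi(X)\ge0$ we have $-24H(X)\le\delta(X)+8g\log2\pi$. Insert the bound of Theorem~\ref{local} for $p=\infty$ into this inequality and into \eqref{wilms2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corparshin}]
Let $X$ be such a curve outside $Z$. By \eqref{global} and Theorem~\ref{main},
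$$12h(X)\le(1+a)h_\delta(X)+c\le\tfrac43(1+a)\eta_g\,h(X)+O(1).$$
The assumption on $a$ says that $\frac43(1+a)\eta_g<12$. Hence $h(X)$ is bounded from above. By the Northcott property of the Faltings height \cite{Fal83} and Torelli's theorem, the curves of bounded height over number fields of degree at most $d$ give only finitely many points of the moduli space. So all the curves in question lie in the union of $Z$ and a finite set.
\end{proof}

\end{document}
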